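\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\title[Holonomy of negatively curved Finsler metrics]{Negatively curved Finsler
metrics in odd dimensions\\ are Riemannian or have maximal holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathfrak X}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
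\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We determine the closure of the restricted holonomy group of every closed
Finsler manifold of negative flag curvature and odd dimension. Unless the metric
is Riemannian, this closure is the identity component of the diffeomorphism
group of the indicatrix, or of the centralizer of a free involution. The same
holds for every Finsler metric in odd dimension whose flag curvature has no zero
at one point and whose geodesic flow has no nonconstant smooth first integral.
\end{abstract}

\maketitle

\section{Introduction}

The classification of holonomy groups by M.~Berger and J.~Simons
\cite{Berger,Simons} is one of the basic structure theorems of Riemannian
geometry. It provides a short list containing the holonomy group of every
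irreducible metric, however special the metric may be.

For a Finsler metric the parallel translation is nonlinear, and the holonomy
group at $x$ consists of diffeomorphisms of the indicatrix $\I_x$. It has been
determined only for particular families. Z.~Szab\'o \cite{Szabo} showed that
Berwald metrics have Riemannian holonomy groups. Landsberg metrics have
finite-dimensional holonomy \cite{Kozma}, and according to the recent preprints
\cite{MaoZhou,LiMaoZhou} they are Berwald on closed manifolds of dimension at
least three. At the other extreme, the holonomy group is dense in the identity
component $\Diff_0(\I_x)$ for the standard Funk metric and some other
projectively flat metrics of constant curvature. This is due to Z.~Muzsnay and
P.~T.~Nagy \cite{MN} for surfaces and to A.~Mezrag and Z.~Muzsnay \cite{MM} in
higher dimensions.

B.~Hubicska, V.~S.~Matveev and Z.~Muzsnay \cite{HMM} proved that a generic
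Finsler metric has infinite-dimensional holonomy. They conjectured that
generically the holonomy group is the full diffeomorphism group, and they asked
for new metrics with finite-dimensional holonomy. A genericity theorem cannot
decide whether a given metric is exceptional. We show that, on closed negatively
curved manifolds of odd dimension, the Riemannian metrics are the only
exceptions, up to an involution which is unavoidable for reversible metrics.

Let $\G_x$ be the $C^\infty$-closure of the group of parallel translations along
contractible loops at $x$. We call the holonomy \emph{maximal} if there is a
finite group $\Gamma$, acting freely on $\I_x$, such that $\G_x$ is the identity
component $\Diff_0^\Gamma(\I_x)$ of the centralizer of $\Gamma$ in
$\Diff(\I_x)$. In this case $\G_x$ induces all of $\Diff_0(\I_x/\Gamma)$.

\begin{theorem}\label{thm:main}
Let $(M,F)$ be a closed connected Finsler manifold of odd dimension $n\ge3$ and
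negative flag curvature. Then exactly one of the following holds:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $F$ is Riemannian and $\G_x=SO(n)$;
\item $\G_x=\Diff_0(\I_x)$;
\item $\G_x=\Diff_0^{\{\Id,\sigma\}}(\I_x)$ for a free involution $\sigma$.
\end{enumerate}
If $F$ is reversible and not Riemannian, then \emph{(c)} holds with
$\sigma(y)=-y$.
\end{theorem}

No genericity, symmetry, analyticity or pinching is assumed. In particular,
\emph{every} non-Riemannian metric in this class has infinite-dimensional
holonomy, and the conformal, projective and volume preserving groups never
occur.

We use the compactness of $M$ only through the dynamics of the geodesic flow. By
a \emph{first integral} of a flow we mean a smooth function which is constant
along its trajectories. The geodesic flow is considered on the unit tangent
bundle; its frame flow is defined in Section~\ref{sec:geodesics}.

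\begin{theorem}\label{thm:general}
Let $(M,F)$ be a connected Finsler manifold of dimension $n\ge3$, and suppose
that at one point of $M$ all flag curvatures are nonzero. Assume one of the
following:
\begin{enumerate}[label=\emph{(\Alph*)}]
\item $n$ is odd and all first integrals of the geodesic flow are constant;
\item all first integrals of the frame flow are locally constant.
\end{enumerate}
Then $F$ is Riemannian or its holonomy is maximal.
\end{theorem}

\begin{corollary}\label{cor:hyp}
On a closed connected manifold of any dimension $n\ge3$, every Riemannian metric
of constant negative curvature has a $C^\infty$-neighbourhood in which all
non-Riemannian Finsler metrics have maximal holonomy.
\end{corollary}

The assumption on first integrals cannot be dropped. The metrics obtained from
the round sphere by Zermelo navigation with a Killing field have flag curvature
$1$ and vanishing $S$-curvature \cite{BRS,ShenK0}, so their holonomy preserves a
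volume. Two questions are left open. We do not know whether case (c) forces
reversibility. We also do not know whether, on closed negatively curved
manifolds of even dimension, the dichotomy holds without (B). The ergodicity of
frame flows in even dimensions is a difficult problem already for Riemannian
metrics, see \cite{CLMS}.

The proof has three steps. In Section~\ref{sec:geodesics} we use the fact that
parallel translation along a geodesic is linear to second order at the velocity
vector. Comparing a holonomy-invariant structure with the linear structure of
the tangent spaces therefore produces tensors invariant under the geodesic flow.
The topology of spheres restricts such tensors severely; this use of topology is
borrowed from the work of M.~Brin and M.~Gromov \cite{BG} on frame flows. In
Section~\ref{sec:jets} we combine these restrictions with the symmetry of the
Berwald tensor and Deicke's theorem. The outcome is that the holonomy algebra of
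a non-Riemannian metric realizes all $2$-jets of vector fields. The last step,
in Section~\ref{sec:max}, is a statement about groups of diffeomorphisms.

Following \cite{HMM}, a space of vector fields is called \emph{$k$-jet
generating} at a point if every $k$-jet of a vector field at this point is the
jet of one of its elements.

\begin{theorem}\label{thm:lie}
Let $\Sigma$ be a closed simply connected manifold of dimension $m\ge2$, and let
$\G$ be a closed subgroup of $\Diff(\Sigma)$. Suppose that the Lie algebra $\h$
of vector fields whose flows lie in $\G$ is $2$-jet generating at every point.
Then the group $\Gamma$ of diffeomorphisms preserving each element of $\h$ is
finite and acts freely, and $\h$ consists of all $\Gamma$-invariant vector
fields.
\end{theorem}

The counterpart of Theorem~\ref{thm:lie} for formal vector fields belongs to the
classical theory of Lie and Cartan, see \cite{SS}. In \cite[Theorem~1.2]{HMM} a
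$3$-jet generating algebra is shown to be infinite-dimensional. To pass from
jets to global vector fields, we prove that the orthogonal projection onto the
$L^2$-closure of $\h$ is a pseudodifferential operator, using the commutator
method of R.~Beals and of R.~Coifman and Y.~Meyer \cite{Beals,CM}.

\section{Preliminaries}

Throughout, $M$ is connected, $n=\dim M\ge3$ and $m=n-1$. Finsler metrics are
smooth and strongly convex on $TM\setminus\{0\}$, and need not be reversible.
The standard facts recalled below can be found in \cite{BCS}.

\subsection{Finsler manifolds, the indicatrix}

Put $\E=\frac12F^2$ and $g_{ij}=\partial^2\E/\partial y^i\partial y^j$. The
indicatrix $\I_x=\{y\in T_xM:F(x,y)=1\}$ is diffeomorphic to $S^m$. The union of
the indicatrices is the unit tangent bundle $\I M$.

Let $h$ be the restriction of $g$ to $\I_x$, and let $D$ be the flat connection
of the vector space $T_xM$. The formula
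\begin{equation}\label{eq:centro}
D_UW=\nabla_UW-h(U,W)\,y
\end{equation}
defines a torsion-free connection $\nabla$ on $\I_x$, the \emph{centro-affine
connection}. Since $D$ is flat,
\begin{equation}\label{eq:curv}
R^\nabla(u,v)w=h(v,w)u-h(u,w)v,\qquad \operatorname{Ric}^\nabla=(m-1)h.
\end{equation}
The density $\omega=|\iota_y(dy^1\wedge\dots\wedge dy^n)|$ on $\I_x$ satisfies
$\nabla\omega=0$, and $\vol_h=\sqrt{\det g}\;\omega$. We will use Deicke's
theorem \cite{Deicke}, \cite[\S14.4]{BCS}: \emph{if $\det g$ does not depend on
$y$, then $F$ is Riemannian.}

\subsection{Parallel translation and curvature}

Write the geodesic equation as $\ddot x^i+2G^i(x,\dot x)=0$, and put
$G^i_j=\partial G^i/\partial y^j$. The parallel translation
$P_t\colon T_{c(0)}M\to T_{c(t)}M$ along a curve $c$ solves
\begin{equation}\label{eq:transport}
\tfrac{d}{dt}P_t^i(y)=-G^i_j\bigl(c(t),P_t(y)\bigr)\,\dot c^j(t),\qquad P_0=\Id .
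\end{equation}
It is positively homogeneous and preserves $\E$. The \emph{Berwald tensor}
$B^i_{jkl}=\partial^3G^i/\partial y^j\partial y^k\partial y^l$ is symmetric in
its lower indices and satisfies $B(y,\cdot,\cdot)=0$.

The transformation law of a connection, and two differentiations of
$\E\circ P_t=\E$, give
\begin{equation}\label{eq:pullback}
P_t^*D-D=(dP_t)^{-1}d^2P_t,\qquad P_t^*g-g=-d\E(d^2P_t),
\end{equation}
where all derivatives are taken in the fibres. Let $u=\dot c(0)$. By
\eqref{eq:transport}, $\frac d{dt}\big|_0d^2P_t=-B(u,\cdot,\cdot)$. Since $P_t$
preserves the radial field, we obtain on the indicatrix
\begin{equation}\label{eq:variation}
\tfrac d{dt}\big|_0P_t^*h=d\E\bigl(B(u,\cdot,\cdot)\bigr),\qquad
\tfrac d{dt}\big|_0P_t^*\nabla=-B^\top(u,\cdot,\cdot).
\end{equation}
Here $B^\top$ is the projection of $B$ to $T_y\I_x$ along $y$.

The curvature of the parallel translation assigns to $u,v\in T_xM$ a vector
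field $R(u,v)$ on $\I_x$. Up to the sign convention, the flag curvature of
$y\in\I_x$ and a unit vector $u\in T_y\I_x$ is $h(R(u,y)(y),u)$. If all flag
curvatures at $x$ are nonzero, the map $u\mapsto R(u,y)(y)$ is injective on
$T_y\I_x$. The curvature vector fields then span every tangent space of $\I_x$.

\subsection{The holonomy group and its Lie algebra}

Let $\h_x$ be the set of vector fields on $\I_x$ whose flows lie in $\G_x$. We
call it the \emph{holonomy algebra}.

\begin{property}[see \cite{HM}]\label{prop:hol}\
\begin{enumerate}
\item For a closed subgroup $\G$ of the diffeomorphism group of a closed
manifold, the vector fields whose flows lie in $\G$ form a $C^\infty$-closed,
$\G$-invariant Lie algebra.
\item The curvature vector fields $R(u,v)$ belong to $\h_x$.
\end{enumerate}
\end{property}

A \emph{translation} is a map $\I_x\to\I_{x'}$ composed of an element of $\G_x$
and a parallel translation along a curve from $x$ to $x'$. Translations carry
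$\h_x$ to $\h_{x'}$. Hence, under the curvature hypothesis of
Theorem~\ref{thm:general}, each $\h_x$ spans every tangent space of $\I_x$. We
assume this from now on.

\begin{definition}
A field of objects on the indicatrices (tensors, densities, connections,
subspaces of these, and so on) is \emph{parallel} if all translations preserve
it.
\end{definition}

\begin{remark}\label{rem:smooth}
An object defined at each point $y\in\I_x$ in terms of $\h_x$ alone is parallel.
It also depends smoothly on the point of $\I M$. Indeed, choose
$X_1,\dots,X_m\in\h_x$ independent at $y$, and compose $\exp(\sum t_iX_i)$ with
parallel translations along coordinate segments. This gives a smooth family of
translations $\Phi_z$, defined for $z\in\I M$ near $y$, with $\Phi_z(y)=z$.
\end{remark}

\section{On the parallel translation along geodesics}\label{sec:geodesics}

\begin{proposition}\label{prop:2jet}
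Let $c$ be a unit speed geodesic and $y=\dot c(0)$. Then $P_t(y)=\dot c(t)$, and
at the point $y$ we have $P_t^*h=h$ and $P_t^*\nabla=\nabla$.
\end{proposition}

\begin{proof}
The first claim is the geodesic equation. Differentiating \eqref{eq:transport}
twice gives
\[
\tfrac d{dt}\,\partial_a\partial_bP^i
=-\frac{\partial G^i_j}{\partial y^k}\,\dot c^j\,\partial_a\partial_bP^k
-B^i_{jkl}\,\dot c^j\,\partial_aP^k\,\partial_bP^l .
\]
At $y$ the tensor $B$ is evaluated at $\dot c(t)$, so the last term vanishes.
Since $d^2P_0=0$, it follows that $d^2P_t(y)=0$ for all $t$. Now apply
\eqref{eq:pullback}.
\end{proof}

Consider the principal $O(m)$-bundle over $\I M$ formed by the $h$-orthonormal
frames of the spaces $T_y\I_x$. By Proposition~\ref{prop:2jet}, the maps
$dP_t(y)$ lift the geodesic flow to this bundle. The lift is the \emph{frame
flow}. Completeness of these flows is not needed. Note that each of (A) and (B)
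implies that all first integrals of the geodesic flow are constant.

\begin{definition}
A smooth field of tensors on the spaces $T_y\I_x$, $y\in\I M$, is \emph{flow
invariant} if it is preserved by the maps $dP_t(y)$ of
Proposition~\ref{prop:2jet}.
\end{definition}

Thus any smooth tensor field built pointwise from parallel objects, the metric
$h$ and the Christoffel symbols of $\nabla$ is flow invariant.

\begin{proposition}\label{prop:volume}
Suppose that all first integrals of the geodesic flow are constant. If the
indicatrices carry a parallel positive smooth density $\mu$, then $F$ is
Riemannian.
\end{proposition}

\begin{proof}
Write $\nabla\mu=\alpha\otimes\mu$, so that $\alpha=d\log(\mu/\omega)$ on each
indicatrix. The form $\alpha$ is flow invariant. Hence $|\alpha|_h^2$ is a first
integral, and is therefore constant. It vanishes at a maximum of $\mu/\omega$ on
an indicatrix, so $\alpha=0$. The function $\mu/\vol_h$ is also a first
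integral. Consequently $\vol_h/\omega=\sqrt{\det g}$ is constant on each
indicatrix, and Deicke's theorem applies.
\end{proof}

In negative curvature this is close to the rigidity theorem of Z.~Shen
\cite{ShenS} for metrics of constant $S$-curvature.

We next use a theorem of P.~Leonard \cite{Leonard}: \emph{if $m$ is even and the
structure group of the tangent bundle of $S^m$ reduces to a proper closed
connected subgroup of $SO(m)$, then $m=6$ and the subgroup is $SU(3)$ or
$U(3)$.}

\begin{proposition}\label{prop:isotropic}
Assume \emph{(A)} or \emph{(B)}, and let finitely many flow invariant tensor
fields be given. Their values at any $y\in\I_x$ are fixed by a group
$H\subset SO(T_y\I_x,h)$, where either $H=SO(m)$, or $m=6$ and $H=SU(3)$. In
particular, a flow invariant tensor of rank three is totally skew-symmetric
after its indices are lowered with $h$.
\end{proposition}

\begin{proof}
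The components of the given tensors define an $O(m)$-equivariant map $\tau$ from
the frame bundle to a representation space of $O(m)$. This map is constant along
the frame flow. In case (B) it is locally constant, so its values are fixed by
$SO(m)$.

In case (A), the composition of $\tau$ with an $O(m)$-invariant polynomial is a
first integral of the geodesic flow, hence a constant. Invariant polynomials
separate the orbits of a compact group. Thus $\tau$ takes values in a single
orbit $O(m)w$, and $\tau^{-1}(w)$ is a reduction of the frame bundle to the
stabilizer $K$ of $w$. Over the simply connected manifold $\I_x\cong S^m$, a
connected component of $\tau^{-1}(w)$ is a reduction to the identity component
of $K$. Leonard's theorem now gives $H$.

The group $SO(m)$ fixes no nonzero tensor of rank three, except for multiples of
the volume form when $m=3$. The tensors of rank three fixed by $SU(3)$ are
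spanned by the real and imaginary parts of the complex volume form.
\end{proof}

\section{The jets of the holonomy algebra}\label{sec:jets}

In this section $F$ satisfies the hypotheses of Theorem~\ref{thm:general} and is
\emph{not} Riemannian. By Proposition~\ref{prop:volume} there is no parallel
positive density. In particular, $h$ is not parallel.

For $y\in\I_x$ put $T=T_y\I_x$ and
\begin{align*}
\g_0&=\{\,dX(y): X\in\h_x,\ X(y)=0\,\}\subset\gl(T),\\
\g_1&=\{\,d^2X(y): X\in\h_x,\ X(y)=0,\ dX(y)=0\,\}\subset S^2T^*\otimes T .
\end{align*}
Then $\g_0$ is a Lie subalgebra. Taking brackets with elements of $\h_x$ shows
that $\g_1$ is a $\g_0$-submodule, and that $q(u,\cdot)\in\g_0$ for $q\in\g_1$
and $u\in T$. By Remark~\ref{rem:smooth}, these spaces form parallel smooth
bundles over $\I M$. Since translations act transitively on $\I M$, their
algebraic type is the same at all points.

\begin{proposition}\label{prop:trace}
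The algebra $\g_0$ contains an element of nonzero trace.
\end{proposition}

\begin{proof}
Otherwise $\dv_\omega X(y)$ depends only on $X(y)$ for $X\in\h_x$. Hence there
is a $1$-form $\alpha$ on $\I_x$ with $\alpha(X)=\dv_\omega X$ for all
$X\in\h_x$. The identity
\begin{equation}\label{eq:div}
\dv[X,Y]=X(\dv Y)-Y(\dv X)
\end{equation}
shows that $\alpha$ is closed, so $\alpha=df$. The density $e^{-f}\omega$ is
preserved by $\h_x$. Normalized to have total mass one, it is the only such
density. It is therefore parallel, a contradiction.
\end{proof}

\begin{proposition}\label{prop:normal}
We have $[\so(T,h),\g_0]\subset\g_0$.
\end{proposition}

\begin{proof}
Give $\gl(T)$ the inner product induced by $h$. For $X\in\h_x$, the orthogonal
projection of the endomorphism $(\nabla X)_y\colon w\mapsto\nabla_wX$ to
$\g_0^\perp$ depends only on $u=X(y)$. Denote it by $\Theta(u)$. The tensor
$\Theta$ and the orthogonal projection onto $\g_0$ are flow invariant. Let $H$
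be the group given for this pair by Proposition~\ref{prop:isotropic}. Then $H$
normalizes $\g_0$, and
\begin{equation}\label{eq:skew}
\Theta(u)w=-\Theta(w)u .
\end{equation}

We claim that $\Theta=0$. By Proposition~\ref{prop:trace}, $\g_0$ has an element
of trace $m$. Let $A\in\g_0$ be its average over $H$. As $H$ is irreducible,
$A=\Id+J$ with $J$ skew-symmetric. Choose $X\in\h_x$ with $X(y)=0$ and
$dX(y)=A$. Given $u\in T$, choose $Y\in\h_x$ with $Y(y)=u$ and
$(\nabla Y)_y=\Theta(u)$. The field $Z=[Y,X]=\nabla_YX-\nabla_XY$ satisfies
\[
Z(y)=Au,\qquad (\nabla Z)_y=(\nabla^2X)_y(\cdot,u)+[A,\Theta(u)] .
\]
By the definition of $\Theta$,
\[
\Theta(u)+\Theta(Ju)-[J,\Theta(u)]-(\nabla^2X)_y(\cdot,u)\ \in\ \g_0 .
\]
Take the inner product with $\Theta(u)\in\g_0^\perp$ and sum over an orthonormal
basis of $T$. The second and third terms contribute zero because $J$ is
skew-symmetric. The tensor $(\nabla^2X)_y$ is symmetric since $X(y)=0$, so the
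last term contributes zero by \eqref{eq:skew}. What remains is $|\Theta|^2=0$.

Thus $\nabla X$ is a section of $\g_0$ for every $X\in\h_x$. If $a$ is a section
of $\g_0$ over $\I_x$, so is its Lie derivative $\mathcal L_Xa$, and hence so is
$\nabla_Xa=\mathcal L_Xa+[\nabla X,a]$. Therefore $\nabla$ preserves the bundle
$\g_0$, and its curvature endomorphisms normalize $\g_0$. By \eqref{eq:curv}
they span $\so(T,h)$.
\end{proof}

\begin{proposition}\label{prop:linear}
Either $\g_0=\R\Id$ or $\g_0=\gl(T)$.
\end{proposition}

\begin{proof}
Write $\gl(T)=\R\Id\oplus\so(T,h)\oplus S_0$, where $S_0$ consists of the
trace-free symmetric endomorphisms. The $\so(T,h)$-module $S_0$ is irreducible
and does not occur in the other two summands. By Proposition~\ref{prop:normal},
either $S_0\subset\g_0$ or $\g_0\subset\R\Id\oplus\so(T,h)$. In the first case
$\g_0$ contains $[S_0,S_0]=\so(T,h)$, and Proposition~\ref{prop:trace} gives
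$\g_0=\gl(T)$.

In the second case suppose that $\g_0\ne\R\Id$. The skew-symmetric parts of the
elements of $\g_0$ then form a nonzero ideal of $\so(T,h)$. This ideal is
$\so(m)$, or one of the two copies of $\mathfrak{su}(2)$ if $m=4$, and so it
acts irreducibly. Hence the conformal class of $h$ is the only one preserved by
$\g_0$, and this class is parallel. By \eqref{eq:variation} there is a linear
form $\lambda$ such that
\[
d\E\bigl(B(u,v,w)\bigr)=\lambda(u)\,h(v,w),\qquad u,v,w\in T .
\]
The left side is totally symmetric. For a unit vector $v$ orthogonal to $u$ we
get $\lambda(u)=\lambda(v)h(u,v)=0$. Together with $B(y,\cdot,\cdot)=0$, this
shows that the first derivative in \eqref{eq:variation} vanishes for all
$u\in T_xM$. So $h$ is parallel, a contradiction.
\end{proof}

\begin{proposition}\label{prop:generating}
The holonomy algebra $\h_x$ is $2$-jet generating at every point of $\I_x$.
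\end{proposition}

\begin{proof}
The $\gl(T)$-module $S^2T^*\otimes T$ is the sum of two non-isomorphic
irreducible submodules: the space $W_0$ of trace-free tensors, and the space
$W_1$ of tensors $(v,w)\mapsto\beta(v)w+\beta(w)v$ with $\beta\in T^*$. We show
that $\g_1$ lies in neither of them.

Suppose that $\g_1\subset W_i$. By Proposition~\ref{prop:linear} there is
$X\in\h_x$ with $X(y)=0$ and $dX(y)=\Id$. If a torsion-free connection has
Christoffel symbols $\Gamma'$, its Lie derivative along $X$ equals
$d^2X(y)+\Gamma'(y)$ at $y$. So exactly one value of a connection at $y$ is
preserved by $X$. Another choice of $X$ changes this value by an element of
$\g_1$. By Remark~\ref{rem:smooth}, we obtain a parallel smooth field $\Pi$ of
torsion-free connections modulo $W_i$.

If $i=0$, then $\Pi$ determines a connection on the bundle of densities of
$\I_x$. Its curvature $2$-form $\kappa$ is preserved by $\h_x$. With $X$ as
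above, $0=(\mathcal L_X\kappa)_y=2\kappa_y$, so this connection is flat. Its
unique covariantly constant density of mass one is parallel, a contradiction.

If $i=1$, the trace-free part of $\Pi-\nabla$ is a flow invariant tensor of rank
three which is symmetric in two arguments. It vanishes by
Proposition~\ref{prop:isotropic}. Hence the class of $\nabla$ modulo $W_1$ is
parallel, and \eqref{eq:variation} gives
\[
B^\top(u,v,w)=\beta(u,v)w+\beta(u,w)v,\qquad u,v,w\in T,
\]
for a bilinear form $\beta$. For independent $u$ and $v$, the equality
$B^\top(u,v,v)=B^\top(v,v,u)$ yields $\beta(v,v)=0$. Then $B^\top(v,v,v)=0$, and
$B^\top=0$ by polarization. As $B(y,\cdot,\cdot)=0$, the connection $\nabla$ is
parallel. By \eqref{eq:curv} so is $h$, again a contradiction.

In particular $\g_1\neq0$. If $\g_0$ were $\R\Id$, every $q\in\g_1$ would have
the form $q(u,v)=\lambda(u)v$, and symmetry would force $q=0$. Therefore
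$\g_0=\gl(T)$. The submodule $\g_1$ lies in neither $W_0$ nor $W_1$, so it is
all of $S^2T^*\otimes T$.
\end{proof}

\section{Maximality of the holonomy group}\label{sec:max}

\subsection{Proof of Theorem \ref{thm:lie}}\

\smallskip\noindent
\emph{Step 1: $\h$ is $k$-jet generating for every $k$.}
Fix coordinates centred at a point. The homogeneous polynomial vector fields of
degree $d\ge1$ which occur as leading terms of elements of $\h$ form, together
with zero, a $\gl(m)$-submodule. The module of all fields of degree $d$ is the
sum of two non-isomorphic irreducible submodules: the divergence-free fields and
the multiples of the Euler field. If all fields of degrees $2$ and $d\ge2$ occur,
then so does
\[
[x_1^d\partial_2,\,x_2^2\partial_2]=2x_1^dx_2\,\partial_2 .
\]
This field lies in neither submodule, so all fields of degree $d+1$ occur.

\smallskip\noindent
\emph{Step 2: the group $\Gamma$.}
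Let $\h(y)=\{X\in\h:X(y)=0\}$, a subspace of codimension $m$. Suppose that
$\h(y)\ne\h(y')$, and choose $X\in\h(y)$ with $X(y')\ne0$. Let $\chi$ be the
characteristic polynomial of $-dX(y)$. For every $Y\in\h$, the field
$\chi(\ad_X)Y$ vanishes at $y$. Near $y'$, in coordinates with $X=\partial_1$,
it equals $\chi(\partial_1)Y$, and by Step~1 its value at $y'$ is arbitrary.
Hence
\begin{equation}\label{eq:two}
\text{the evaluation map }\ \h\to T_y\Sigma\oplus T_{y'}\Sigma\ \text{ is onto.}
\end{equation}

Now suppose that $\h(y)=\h(y')$. The group $\G^0$ generated by the flows of $\h$
is transitive on $\Sigma$. By the orbit theorem \cite{Sussmann}, the orbit $O$
of $(y,y')$ under its diagonal action is a connected immersed submanifold of
$\Sigma\times\Sigma$, with tangent spaces $\{(X(z),X(z')):X\in\h\}$. Since
$\h(z)=\h(z')$ for $(z,z')\in O$, both projections $O\to\Sigma$ are local
diffeomorphisms. They are equivariant, so families of flows as in
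Remark~\ref{rem:smooth} trivialize them locally. They are thus coverings, and
hence diffeomorphisms. So $O$ is the graph of an element of $\Gamma$ which maps
$y$ to $y'$.

It follows that $\Gamma y$ is the common zero set of $\h(y)$. This set is
closed. It is also discrete, because at each of its points some element of
$\h(y)$ has a nondegenerate zero. Since $\Gamma$ commutes with the transitive
group $\G^0$, it acts freely. Therefore it is finite.

We regard $\h$ as an algebra of vector fields on $N=\Sigma/\Gamma$. There
\eqref{eq:two} holds for all pairs of distinct points. It remains to prove that
$\h=\X(N)$.

\smallskip\noindent
\emph{Step 3: the projection onto $\h$ is a pseudodifferential operator.}
Fix a Riemannian metric on $N$. Let $\mathcal M$ be the closure of
$\h\otimes\mathbb C$ in the Hilbert space of complex $L^2$ vector fields, and
let $Q$ be the orthogonal projection onto $\mathcal M$.

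For $X\in\h$, let $U_t$ be the pull-back by the flow of $X$. It is a strongly
continuous group with generator $\ad_X$, and
\begin{equation}\label{eq:inv}
(1-Q)U_tQ=0 .
\end{equation}
The operator $U_t^*U_t$ is a smooth field of endomorphisms, of the form
$1+tS_X+O(t^2)$. Hence $U_t=U_{-t}^*(1+tS_X+O(t^2))$. The adjoint of
\eqref{eq:inv} gives $QU_{-t}^*(1-Q)=0$, and so
\[
U_tQ-QU_t=-QU_t(1-Q)=-t\,QU_{-t}^*S_X(1-Q)+O(t^2)
\]
in the operator norm. Let $\delta_XA$ denote the strong derivative of
$U_tAU_{-t}$ at $t=0$, when it exists. Then $\delta_X$ is a derivation, and
$\delta_XQ=-QS_X(1-Q)$. Thus all $\delta_X$ preserve the algebra $\mathcal A$ of
bounded operators generated by $Q$ and the smooth endomorphism fields.

Let $\mathcal K$ be the $C^\infty(N\times N)$-module generated by the Schwartz
kernels of the elements of $\mathcal A$. Its elements are kernels of bounded
operators, because a smooth function on $N\times N$ is a sum
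$\sum a_j(x)b_j(x')$ with $\sum\|a_j\|_\infty\|b_j\|_\infty<\infty$. It is
stable under smooth endomorphisms of the bundle in which the kernels take
values. The kernel of $\delta_XA$ is the Lie derivative of the kernel of $A$
along the field $X\oplus X$ on $N\times N$. Hence $\mathcal K$ is stable under
covariant differentiation along these fields.

The fields $X\oplus X$, $X\in\h$, generate the module of all vector fields
tangent to the diagonal. Off the diagonal this is \eqref{eq:two}. Near the
diagonal, in coordinates $x$ and $z=x'-x$, that module is generated by
$\partial_{x_i}$ and $z_j\partial_{z_k}$, and
\[
X\oplus X=X^i(x)\,\partial_{x_i}+a^k_j(x,z)\,z_j\partial_{z_k},
\qquad a^k_j(x,0)=\partial_jX^k(x).
\]
For $m+m^2$ fields with independent $1$-jets, the matrix of coefficients is
locally invertible. This proves the claim. Consequently $\mathcal K$ is stable
under differentiation along all fields tangent to the diagonal.

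Kernels of bounded operators lie in one fixed Sobolev space. So the kernel of
$Q$ is smooth off the diagonal. For a cut-off function $\psi$ supported in a
chart, consider the matrix function
$q(x,\xi)=e^{-ix\cdot\xi}(\psi Q\psi)(e^{ix\cdot\xi})$. Applying any product of
the operators $\partial_{x_i}$, $\partial_{\xi_i}$ and $\xi_j\partial_{\xi_k}$
to $q$ amounts to replacing the kernel of $\psi Q\psi$ by another element of
$\mathcal K$, supported in the same compact set. The result is therefore bounded
in $L^2(dx)$, uniformly in $\xi$. By the Sobolev embedding theorem,
\[
|\partial_x^\alpha\partial_\xi^\beta q(x,\xi)|\le C_{\alpha\beta}(1+|\xi|)^{-|\beta|}.
\]
So $Q$ is a pseudodifferential operator of order $0$. From now on $q$ denotes
its symbol, and we use the standard calculus \cite[\S18.1]{Hormander}.

\smallskip\noindent
\emph{Step 4: the symbol of $Q$.}
We have $q^2=q=q^*$ up to $O(|\xi|^{-1})$. Differentiating \eqref{eq:inv} gives
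$(1-Q)\ad_XQ=0$, that is, $(1-Q)[\ad_X,Q]=0$. Since $\ad_X$ has symbol
$i\xi(X)-dX$, it follows that
\begin{equation}\label{eq:symbol}
(1-q)\bigl(X\cdot\partial_xq-(\xi\circ dX)\cdot\partial_\xi q-dX\circ q\bigr)
=O(|\xi|^{-1}).
\end{equation}
Consider a sequence $(x_j,\xi_j)$ with $|\xi_j|\to\infty$, $x_j\to x$,
$\xi_j/|\xi_j|\to\eta$ and $q(x_j,\xi_j)\to q_\infty$. Then $q_\infty$ is an
orthogonal projection. For an endomorphism $A$ of $T_xN$ with $\eta\circ A=0$,
choose $X\in\h$ with $X(x)=0$ and $dX(x)=A$. In the limit, \eqref{eq:symbol}
gives $(1-q_\infty)Aq_\infty=0$. So the range of $q_\infty$ is invariant under
all such $A$. It is therefore zero, or the complexification of $\ker\eta$, or
the whole complexified tangent space.

For large $r$, the trace of $q$ is close to an integer on the set $\{|\xi|>r\}$,
which is connected because $m\ge2$. Hence the rank of $q_\infty$ is the same for
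all sequences.

If the rank is $0$, then $q$ tends to zero at infinity, and $Q$ is compact. Then
$\mathcal M$ is finite-dimensional, contrary to Step~1.

Suppose that the rank is $m-1$. The operator $K=\dv\circ\,Q$ has order one, and
its symbol satisfies $k=i\xi\circ q+O(1)=o(|\xi|)$. Fix $x\in N$. As
$s\to\infty$, the functions $\xi\mapsto s^{-1}k(x,s\xi)$ on an annulus are
bounded in $C^\infty$ and tend to zero uniformly. So they tend to zero in
$C^\infty$, that is,
\begin{equation}\label{eq:small}
\partial_\xi^\beta k(x,\xi)=o(|\xi|^{1-|\beta|})\qquad\text{for all }\beta .
\end{equation}
Applying \eqref{eq:div} to smooth fields $Y$ in the range of $Q$ gives
\begin{equation}\label{eq:K}
(X\circ K-K\circ\ad_X)\circ Q=d(\dv X)\circ Q .
\end{equation}
Fix a covector $\eta\ne0$ at $x$. Choose $X\in\h$ with $X(x)=0$ and $dX(x)=0$,
such that $d(\dv X)_x$ does not vanish on $\ker\eta$. The symbol of
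$X\circ K-K\circ\ad_X$ is $e_1+e_0$ modulo symbols of order $-1$, where
\[
e_1=X\cdot\partial_xk-(\xi\circ dX)\cdot\partial_\xi k+k\circ dX,
\]
and $e_0$ is a sum of contractions of $\partial_\xi^2k\otimes\xi\otimes d^2X$
and $\partial_\xi k\otimes d^2X$. At the point $x$ we have $e_1(x,\xi)=0$ for
all $\xi$, and $e_0(x,\xi)=o(1)$ by \eqref{eq:small}. By the composition
formula, the symbol of the left side of \eqref{eq:K} at $(x,s\eta)$ tends to
zero as $s\to\infty$. The symbol of the right side tends to
$d(\dv X)_x\circ q_\infty\ne0$. This is a contradiction.

Thus the rank is $m$, and $1-Q$ is a compact projection.

\smallskip\noindent
\emph{Step 5: $\h=\X(N)$.}
By Step~4, the space $\mathcal M^\perp$ is finite-dimensional. It consists of
smooth fields, since $1-Q$ maps the smooth fields onto a dense subspace of it.
Identify its real elements with the $1$-form valued densities annihilating $\h$.
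This space is stable under $\mathcal L_X$ for $X\in\h$.

Suppose that one of its elements $\nu$ is nonzero at a point. After scaling
$\nu$, choose coordinates centred there with $\nu(0)=dx_1\otimes|dx|$. By
Step~1, for each $d\ge1$ there is $X_d\in\h$ with $d$-jet $x_1^d\partial_1$. Then
\[
\mathcal L_{X_d}\nu=2d\,x_1^{d-1}\,dx_1\otimes|dx|+O(|x|^d).
\]
These elements are linearly independent, a contradiction. So $\h$ is dense in
the space of real $L^2$ vector fields.

Finally, let $X_1,\dots,X_r\in\h$ span all tangent spaces of $N$, let
$\rho_\varepsilon$ be a standard mollifier on $\R^r$, and put
\[
T_\varepsilon Y=\int_{\R^r}\rho_\varepsilon(t)\,
\exp\Bigl(\sum t_iX_i\Bigr)^{\!*}Y\,dt .
\]
The maps $t\mapsto\exp(\sum t_iX_i)(x)$ are submersions near $t=0$. So, for
small $\varepsilon$, the operator $T_\varepsilon$ has a smooth kernel and is
continuous from $L^2$ to $C^\infty$. By Property~\ref{prop:hol}, $\h$ is
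$C^\infty$-closed and $T_\varepsilon\h\subset\h$. By density,
$T_\varepsilon Y\in\h$ for every $Y\in\X(N)$. As $T_\varepsilon Y\to Y$ in
$C^\infty$, we conclude that $Y\in\h$. \qed

\subsection{Proof of Theorem \ref{thm:general}}

Suppose that $F$ is not Riemannian. By Proposition~\ref{prop:generating} and
Theorem~\ref{thm:lie}, $\h_x$ is the algebra of all vector fields invariant
under a finite group $\Gamma$ acting freely on $\I_x$.

An element of $\Diff_0^\Gamma(\I_x)$ is the time-one map of a time-dependent
$\Gamma$-invariant vector field. It is thus a $C^\infty$-limit of products of
flows of elements of $\h_x$, and lies in $\G_x$.

Conversely, a parallel translation along a contractible loop preserves $\h_x$,
and so it normalizes $\Gamma$. Contracting the loop joins it to the identity by
a path of such translations. Since $\Gamma$ is finite, this path lies in the
centralizer of $\Gamma$. Taking the closure gives
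$\G_x\subset\Diff_0^\Gamma(\I_x)$. \qed

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:hyp}}

The geodesic flow of a closed Finsler manifold of negative flag curvature is
Anosov \cite{Foulon}. It preserves the Liouville volume and is therefore ergodic
\cite{Anosov}. So (A) holds, and Theorem~\ref{thm:general} applies.

If $F$ is Riemannian, its restricted holonomy group is transitive on the unit
sphere. As $n$ is odd, the group is $SO(n)$ or $G_2$, and the latter is excluded
because it forces the Ricci curvature to vanish. This is case (a).

Otherwise the holonomy is maximal. The order of $\Gamma$ divides
$\chi(S^{n-1})=2$, which gives (b) or (c). If $F$ is reversible, then
$G^i_j(x,-y)=-G^i_j(x,y)$. So $y\mapsto-y$ commutes with all parallel
translations and belongs to $\Gamma$. This proves Theorem~\ref{thm:main}.

For the corollary we may pass to the orientation cover. The time-one map of the
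oriented frame flow of a closed manifold of constant negative curvature is
stably ergodic: all sufficiently close smooth diffeomorphisms preserving the
same volume are ergodic \cite{BP}. Let $F$ be a nearby Finsler metric. Its flag
curvature is negative. Its frame flow preserves the product of the Liouville and
Haar measures. Radial projection and the Gram--Schmidt process identify the two
frame bundles, and by Moser's lemma a further diffeomorphism close to the
identity matches the normalized volumes. The two time-one maps are then close.
So (B) holds for $F$, and Theorem~\ref{thm:general} applies. \qed

\begin{remark}
The closure in the definition of $\G_x$ is necessary, and the conjecture of
\cite{HMM} has to be read in this sense. By \eqref{eq:transport} and Gronwall's
inequality, loops of bounded length in a compact part of $M$ give a relatively
compact set of diffeomorphisms. So the holonomy group is contained in a
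countable union of compact sets. By Baire's theorem it cannot contain
$\Diff_0^\Gamma(\I_x)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anosov} D.~V.~Anosov. Geodesic flows on closed Riemannian manifolds of
negative curvature. \emph{Trudy Mat. Inst. Steklov.}, 90, 1967.

\bibitem{BCS} D.~Bao, S.-S.~Chern and Z.~Shen. \emph{An Introduction to
Riemann--Finsler Geometry.} Springer, 2000.

\bibitem{BRS} D.~Bao, C.~Robles and Z.~Shen. Zermelo navigation on Riemannian
manifolds. \emph{J. Differential Geom.}, 66:377--435, 2004.

\bibitem{Beals} R.~Beals. Characterization of pseudodifferential operators and
applications. \emph{Duke Math. J.}, 44:45--57, 1977.

\bibitem{Berger} M.~Berger. Sur les groupes d'holonomie homog\`ene des
vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes.
\emph{Bull. Soc. Math. France}, 83:279--330, 1955.

\bibitem{BG} M.~Brin and M.~Gromov. On the ergodicity of frame flows.
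\emph{Invent. Math.}, 60:1--7, 1980.

\bibitem{BP} K.~Burns and M.~Pollicott. Stable ergodicity and frame flows.
\emph{Geom. Dedicata}, 98:189--210, 2003.

\bibitem{CLMS} M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu and U.~Semmelmann. On the
ergodicity of the frame flow on even-dimensional manifolds. \emph{Invent.
Math.}, 238:1067--1110, 2024.

\bibitem{CM} R.~Coifman and Y.~Meyer. Au del\`a des op\'erateurs
pseudo-diff\'erentiels. \emph{Ast\'erisque}, 57, 1978.

\bibitem{Deicke} A.~Deicke. \"Uber die Finsler-R\"aume mit $A_i=0$.
\emph{Arch. Math.}, 4:45--51, 1953.

\bibitem{Foulon} P.~Foulon. Estimation de l'entropie des syst\`emes lagrangiens
sans points conjugu\'es. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.},
57:117--146, 1992.

\bibitem{Hormander} L.~H\"ormander. \emph{The Analysis of Linear Partial
Differential Operators III.} Springer, 1985.

\bibitem{HMM} B.~Hubicska, V.~S.~Matveev and Z.~Muzsnay. Almost all Finsler
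metrics have infinite dimensional holonomy group. arXiv:2007.12396, 2020.

\bibitem{HM} B.~Hubicska and Z.~Muzsnay. Tangent Lie algebra of a diffeomorphism
group and application to holonomy theory. \emph{J. Geom. Anal.}, 30:107--123,
2020.

\bibitem{Kozma} L.~Kozma. On holonomy groups of Landsberg manifolds.
\emph{Tensor (N.S.)}, 62:87--90, 2000.

\bibitem{Leonard} P.~Leonard. $G$-structures on spheres. \emph{Trans. Amer.
Math. Soc.}, 157:311--327, 1971.

\bibitem{LiMaoZhou} Z.~Li, J.~Mao and L.~Zhou. Rigidity of closed Landsberg
manifolds in higher dimensions. arXiv:2611.35968, 2026.

\bibitem{MaoZhou} J.~Mao and L.~Zhou. The rigidity of the closed
three-dimensional regular Landsberg metrics. Preprint, 2026.

\bibitem{MM} A.~Mezrag and Z.~Muzsnay. The holonomy of spherically symmetric
projective Finsler metrics of constant curvature. \emph{J. Geom. Anal.},
34: Paper No.~257, 2024.

\bibitem{MN} Z.~Muzsnay and P.~T.~Nagy. Finsler 2-manifolds with maximal
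holonomy group of infinite dimension. \emph{Differential Geom. Appl.}, 39:1--9,
2015.

\bibitem{ShenK0} Z.~Shen. Finsler metrics with $K=0$ and $S=0$. \emph{Canad. J.
Math.}, 55:112--132, 2003.

\bibitem{ShenS} Z.~Shen. Finsler manifolds with nonpositive flag curvature and
constant $S$-curvature. \emph{Math. Z.}, 249:625--639, 2005.

\bibitem{Simons} J.~Simons. On the transitivity of holonomy systems. \emph{Ann.
of Math.}, 76:213--234, 1962.

\bibitem{SS} I.~M.~Singer and S.~Sternberg. The infinite groups of Lie and
Cartan I. \emph{J. Analyse Math.}, 15:1--114, 1965.

\bibitem{Sussmann} H.~J.~Sussmann. Orbits of families of vector fields and
integrability of distributions. \emph{Trans. Amer. Math. Soc.}, 180:171--188,
1973.

\bibitem{Szabo} Z.~I.~Szab\'o. Positive definite Berwald spaces. \emph{Tensor
(N.S.)}, 35:25--39, 1981.

\end{thebibliography}
\end{document}
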